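\documentclass[11pt,letterpaper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[colorlinks=true,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}{Question}
\newcommand{\ksc}{\textsc{$k$-SetCover}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\LOGSNP}{\mathsf{LOGSNP}}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Constant Approximating $k$-SetCover is LOGSNP-hard\\ and Requires Exhaustive Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give gap-producing reductions for \ksc{} that lengthen the witness by only a constant factor and keep working when $k$ grows with the number $N$ of sets. First, \ksc{} reduces to its constant-gap version with parameter $O(k)$, in time single-exponential in $k$. Hence constant approximation is $\LOGSNP$-hard, and approximating the domination number of a tournament within any constant is as hard as computing it. Second, when $k$ is any fixed power of $\log N$, ratio $\log N/(\log\log N)^{O(1)}$ requires time $N^{\Omega(k)}$, unless satisfiability of polynomial-size CNF formulas is subexponential. Third, under the strong exponential time hypothesis for such formulas, no constant ratio is achievable in time $\binom Nk^{1-\eps}$, for $k$ ranging from polylogarithmic to linear in $N$. The reductions are deterministic and do not use the PCP theorem.
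\end{abstract}

\section{Introduction}

An instance of \ksc{} consists of a universe $U$, a family of $N$ subsets of $U$, and an integer $k$. It asks whether $\OPT$, the least number of sets whose union is $U$, is at most $k$. The $\gamma$-gap version only asks to tell $\OPT\le k$ from $\OPT>\gamma k$. Exhaustive search solves the problem by inspecting $\binom Nk$ candidates. The greedy algorithm has ratio $1+\ln|U|$, which is essentially optimal for polynomial time unless $\mathsf P=\mathsf{NP}$ \cite{Fei98,DS14}.

When $k$ is a fixed parameter, little room is left between these two algorithms. Chen and Lin \cite{CL19} proved that constant approximation is $\mathsf{W[1]}$-hard. Larger ratios and tight time bounds followed in \cite{CCK17,KLM19,Lin19,KN21}. Lin, Ren, Sun and Wang \cite{LRSW23} proved $\mathsf{W[2]}$-hardness for every constant ratio, so that at the level of FPT algorithms, approximating is as hard as solving exactly. Recently Guruswami and Ren \cite{GR26}, Lin and Zheng \cite{LZ26}, and Karthik (as reported in both papers) reached ratio $\Omega_k(\log N/\log\log N)$ under $\mathsf{W[1]}\ne\mathsf{FPT}$.

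Much less is known for larger $k$. The case $k=\log N$ is complete for the class $\LOGSNP$ of Papadimitriou and Yannakakis \cite{PY96}. Koch, Strassle and Tan \cite[Conjecture 1]{KST23} conjectured that ratio $\Omega(\log N)$ needs time $N^{\Omega(k)}$ for all $k\le N^{\Omega(1)}$. Question 3 of \cite{LRSW23} asks whether exhaustive search can be beaten for polylogarithmic $k$. All of these lead to one question:
\begin{center}
\textit{Is approximating \ksc{} as hard as solving it, when $k$ grows with the input?}
\end{center}

\medskip\noindent\textbf{Barriers of previous approaches.} Two kinds of reductions are available, and each loses too much in this range.
\begin{itemize}
\item In the gap-producing reductions, one element of the new universe records a hash value for every set of a solution. This limits $k$. The reduction of \cite{LRSW23} needs $N\ge k^{5k}$ and turns $k$ into $2k^5$. That of \cite{GR26} is polynomial for $\gamma k\le\log N/\log\log N$, and that of \cite{LZ26} for $\gamma k^2=O(\log N/\log\log N)$. Theorem 2 of \cite{LRSW23} does allow $k\approx\log^3N$, but it inflates a fixed parameter and gives only a superpolynomial time bound.
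\item The PCP theorem handles large $k$, but its proofs are at least as long as the \emph{instance}, whereas a lower bound of $N^{\Omega(k)}$ needs proofs about as long as the \emph{witness}. A $\LOGSNP$ instance of size $n$ has witnesses of only $\log^2n$ bits. The customary way around such losses was to assume Gap-ETH, which does not survive the recently announced refutations of ETH (see \cite{BDF26,KPS26}).
\end{itemize}

\medskip\noindent\textbf{Our results.} We construct reductions whose witness length is linear. The first one strengthens the main theorem of \cite{LRSW23}.

\begin{theorem}\label{thm:linear}
There is an absolute constant $c$ such that, for every constant $\gamma$, an instance $\Gamma$ of \ksc{} can be reduced to an instance of $\gamma$-gap \textsc{$k'$-SetCover} with $k'\le ck$ in deterministic time $2^{O(k)}|\Gamma|^{O(1)}$.
\end{theorem}

The time is polynomial for $k=O(\log N)$. This gives a PCP-type theorem for $\LOGSNP$. It applies to the best-known complete problem of that class, dominating set in tournaments \cite{MV88,PY96}.

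\begin{corollary}\label{cor:logsnp}
For every constant $\gamma$, the following are $\LOGSNP$-hard under polynomial time reductions: $\gamma$-gap \ksc{} with $k\le\log N$, and approximating the minimum dominating set of a tournament within ratio $\gamma$.
\end{corollary}

The next two theorems are time lower bounds. They assume the exponential time hypothesis or its strong form for CNF formulas of \emph{polynomial size and unbounded width} (CNF-ETH and CNF-SETH), or that 3SAT on $v$ variables needs time $2^{v^{1-o(1)}}$ (Weak ETH). Section~\ref{sec:prelim} discusses these hypotheses.

\begin{theorem}\label{thm:nearlog}
For every rational $\theta>0$ there is a constant $c$ with the following property. On instances with $k=\Theta(\log^\theta N)$ and $|U|\le N$, the $\frac{\log N}{(\log\log N)^c}$-gap problem has no $N^{o(k)}$ time algorithm assuming CNF-ETH. Assuming Weak ETH, it has no $N^{k^{1-\eps}}$ time algorithm for any $\eps>0$.
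\end{theorem}

For polylogarithmic $k$, this proves the conjecture of \cite{KST23} under CNF-ETH, up to a $(\log\log N)^{O(1)}$ factor in the ratio. For constant ratios we also determine the leading constant in the exponent.

\begin{theorem}\label{thm:tight}
Assume CNF-SETH. For all constants $\gamma$ and $\eps>0$, the $\gamma$-gap \ksc{} problem cannot be solved in time $\binom Nk^{1-\eps}(N+|U|)^{O(1)}$. This holds in each of the following ranges:
\begin{itemize}
\item $k=\Theta(\log^\theta N)$ and $|U|\le N$, for any rational $\theta>0$;
\item $k=\Theta(N^\theta)$ and $|U|\le2^{N^\eps}$, for any rational $0<\theta\le1$.
\end{itemize}
The constants in $\Theta(\cdot)$ depend on $\gamma$, $\eps$ and $\theta$.
\end{theorem}

In particular, there is no constant approximation in time $2^{o(N)}|U|^{O(1)}$.

The exponent in Theorem~\ref{thm:tight} cannot be sharpened to the value $k-o(1)$ suggested in Question 3 of \cite{LRSW23}. To see this, try every choice of $k-T$ sets and complete it greedily. If $\OPT\le k$, some choice leaves a part of $U$ that $T$ sets can cover, so we obtain a cover of size at most $k+T\ln|U|$. When $|U|=N^{O(1)}$ and $k=\omega(\log\log N)$, a large constant $T$ gives ratio $o(\log N/\log\log N)$ in time $N^{k-1}$. Thus the algorithm asked about in that question exists, and the meaningful target is $N^{k-o(k)}$.

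We do not settle Question 1 of \cite{LRSW23}, on $\mathsf{W[2]}$-hardness for super-constant ratios. We also do not obtain the ratio of Theorem~\ref{thm:nearlog} and the exponent of Theorem~\ref{thm:tight} simultaneously.

\subsection{Our Techniques}

The sets of the new instance come in groups, and an honest solution picks one set from each group. A cheating solution picks a \emph{list} from each group. An element of the new universe is a \emph{refutation}: a condition on every group that all the listed sets meet, but that no honest solution meets in full. This view is explicit in the templates of \cite{GR26} and the acceptance families of \cite{LZ26}. We include all refutations of at most $\lambda$ bits, so the task is to make them short.

\medskip\noindent\textbf{The Original Proof in \cite{LRSW23}.} There, each auxiliary group stores a hash value of each of the $k$ original sets. Some auxiliary group has a short list and hashes the original lists without collisions. Each entry of this short list then selects $k$ original sets, which miss some element. The refutation names the entries and the missed elements. Avoiding collisions takes many auxiliary groups, and each of them must have room for $k$ hash values.

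\medskip\noindent\textbf{Our Reduction.} We encode the solution by a $t$-dimensional tensor code of constant rate and store all of its axis-parallel lines. As in the list decoding of tensor codes \cite{GGR11,HRW20}, the values on a small random grid select at most one word from the list of every line, one direction at a time. Once a labeling of the grid is fixed, any symbol can be reached through polylogarithmically many lines. The refutation need only mention the selected word of each such line, however long its list is.

The difficulty is that the grid has too many labelings. Lin and Zheng bound a similar quantity with a list-recoverable code that is read in full, which we cannot afford. Instead we add layers of hash values above the tensor code, until a single stored word depends on all of it. At constant rate, a constant fraction of these hash values may collide. Nevertheless, each word in a top list decodes the grid \emph{approximately}, and labelings that fit the lists of the lines are far apart. Only $O(\gamma)$ labelings survive, and each gets its own short refutation. The total length is therefore linear in $\gamma$, which gives Theorem~\ref{thm:nearlog}.

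For Theorem~\ref{thm:linear} an element may involve all $k$ groups, so we must spend $O(1)$ bits per group on average. We identify a set within a list $L$ by about $\log|L|$ code bits. We also arrange the code bits so that those of different groups share lines.

For Theorem~\ref{thm:tight} the rate must be close to $1$, so we cannot store lines. We store single symbols, treat long lists as erasures, and put a locally decodable code underneath the tensor code. This composition follows \cite{HRW20}. We need a zero-error form of it, which we prove directly.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. A \emph{line of direction $d$} in $[n]^t$ is obtained by fixing all coordinates except the $d$-th, which we write as $*$. The $t$-th tensor power of a linear code of length $n$ consists of the arrays on $[n]^t$ whose restriction to every line is a codeword. If the values on a set $A$ of positions can be chosen freely and determine a codeword, then the same is true of $A^t$ in the tensor power.

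We use Hoeffding's bound: the mean of $r$ independent indicator variables exceeds its expectation by $\delta$ or more with probability at most $e^{-2\delta^2r}$, and likewise from below.

\begin{definition}
A \emph{$(K,b,m,w)$-instance} has a universe of $m$ elements and $K$ groups of sets, each indexed by $\{0,1\}^b$. Every element $e$ has a \emph{scope} of at most $w$ groups, where $1\le w\le K$, and only sets from these groups contain $e$. The instance is \emph{solvable} if some selection $x=(x_1,\dots,x_K)$ of one set per group covers the universe.
\end{definition}

A CNF formula with $Kb$ variables, $m$ clauses and width $w\le K$ gives such an instance. A group is a block of $b$ variables, and an assignment to the block is the set of clauses that it satisfies.

Our reductions output $k$ groups of sets. The sets of a group are named by at most $2^b$ \emph{labels}. Each element of the new universe is a \emph{test}, which declares some labels of each group \emph{allowed}. A set contains the test exactly when its label is not allowed. Thus a family of sets fails to be a cover exactly when some test allows all of its labels. We add empty sets so that $N=k2^b$.

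\begin{hypothesis}[CNF-ETH]
There are $\delta>0$ and $C$ such that satisfiability of CNF formulas with $v$ variables and at most $v^C$ clauses cannot be decided in time $O(2^{\delta v})$.
\end{hypothesis}

\begin{hypothesis}[CNF-SETH]
For every $\delta>0$ there is $C$ such that satisfiability of CNF formulas with $v$ variables and at most $v^C$ clauses cannot be decided in time $O(2^{(1-\delta)v})$.
\end{hypothesis}

\begin{hypothesis}[Weak ETH]
For every $\delta>0$, 3SAT on $v$ variables cannot be decided in time $O(2^{v^{1-\delta}})$.
\end{hypothesis}

The announced refutations of ETH and SETH concern formulas of fixed width. Weak ETH and the unbounded-width forms of ETH and SETH are listed in \cite{KPS26} as not known to be ruled out. Our versions also require polynomially many clauses, and we know of no algorithm that contradicts them. The reductions themselves are unconditional.

\begin{lemma}[Width reduction \cite{Sch05}]\label{lem:width}
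Given a CNF formula with $v$ variables and at most $v^C$ clauses, one can list in time $2^{O(v/\log v)}$ formulas with the same bounds and width at most $w=\lceil\log^2v\rceil$, such that the input is satisfiable if and only if one of them is.
\end{lemma}
\begin{proof}
While some clause has more than $w$ literals, pick $w$ of them and branch: either shorten the clause to these literals, or set them all to false. A path has at most $v^C$ steps of the first kind and at most $v/w$ of the second. So there are at most $(v^C+v+1)^{v/w}$ leaves.
\end{proof}

\section{Hashed Tensor Codes}\label{sec:code}

This section builds the object that replaces the threshold graph. Fix an integer $t\ge3$, let $v$ be large in terms of $t$, and let $1\le\beta\le v^{3/2}$ be an integer. Hidden constants depend only on $t$. Let
\begin{itemize}
\item $s=4\lceil\log v\rceil$, $q=2^s$ and $\F=\F_q$;
\item $\Delta$ be the least even integer with $(\Delta/2)^ts\ge6v$;
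\item $\eps=4^{-t}/(16t)$ and $J=16\Delta/\eps$;
\item $r=\lceil2\eps^{-2}\log v\rceil$ and $\Lambda=20tr^{t-1}\beta$.
\end{itemize}
Then $\Delta^ts=O(v)$. Since $v$ is large, we also have $r^t\le\Delta$, $\Delta^t\le v$, $\Lambda\le\sqrt q$ and $J\le s\Delta$.

The hash functions form a lossless expander for small sets, obtained by the usual probabilistic argument. Given an ordered set $X\subseteq\F^\Delta$, we say that an index $i$ \emph{shadows} $a\in X$ if $h_i(a)=h_i(a')$ for some $a'\in X$ that precedes $a$.

\begin{lemma}\label{lem:hash}
In time $q^{O(\Delta\Lambda)}$ one can construct $h_1,\dots,h_J:\F^\Delta\to\F$ such that every $X\subseteq\F^\Delta$ with $|X|\le\Lambda$ has an ordering in which each member is shadowed by at most $\eps J$ indices.
\end{lemma}
\begin{proof}
Put $\mathrm{loss}_i(X)=|X|-|h_i(X)|$ and
\[
Z=\sum_{1\le|X|\le\Lambda}q^{-4\Delta|X|}\prod_{i\in[J]}q^{\mathrm{loss}_i(X)/2}.
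\]
Choose the $h_i$ uniformly and independently, and reveal the values of $h_i$ on $X$ one by one. Each value repeats an earlier one with probability at most $\Lambda/q\le q^{-1/2}$. Hence $\mathbb E\,q^{\mathrm{loss}_i(X)/2}\le2^{|X|}$. As $2^J\le q^\Delta$,
\[
\mathbb EZ\le\sum_{n\ge1}q^{\Delta n}\cdot q^{-4\Delta n}\cdot q^{\Delta n}<1.
\]
Fix the entries of the tables one at a time without increasing the conditional expectation of $Z$. This expectation can be computed in time $q^{O(\Delta\Lambda)}$ by enumerating, for each $X$ and $i$, the possible values of $h_i$ on $X$.

We end with $Z<1$, so $\sum_i\mathrm{loss}_i(X)<8\Delta|X|=\eps J|X|/2$ for every nonempty $X$ with $|X|\le\Lambda$. At most $2\,\mathrm{loss}_i(X)$ members of $X$ share their $h_i$-value with another member. Therefore some member does so for fewer than $\eps J$ indices. Put it last, and order the rest recursively.
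\end{proof}

Let $\mathrm{RS}\subseteq\F^\Delta$ be a Reed--Solomon code of dimension $\Delta/2$. Distinct codewords differ in more than half of the positions.

\begin{definition}[Hashed tensor code]
Write a message of $6v$ bits into $[\Delta/2]^t$, with $s$ bits per point, filling the lines of direction $t$ one after another and padding with zeros. Extend it to a codeword $\tau:[\Delta]^t\to\F$ of the $t$-th tensor power of $\mathrm{RS}$. For $0\le\ell\le t-1$ and $I\in[J]^\ell$, define $\tau_I:[\Delta]^{t-\ell}\to\F$ by
\[
\tau_\emptyset=\tau,\qquad\tau_{(I,i)}(p)=h_i\bigl(\tau_I(*,p)\bigr).
\]
The code has the following \emph{nodes}, each with a \emph{content} in $\F^\Delta$.
\begin{itemize}
\item Every line of $[\Delta]^t$ is a node. Its content is the restriction of $\tau$.
\item For $0\le\ell\le t-1$, every $(I,p)\in[J]^\ell\times[\Delta]^{t-1-\ell}$ is a node of \emph{level} $\ell$. Its content is $\tau_I(*,p)$. The nodes of level $0$ are identified with the lines of direction $1$.
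\end{itemize}
A \emph{word} for a node is a vector in $\F^\Delta$, required to lie in $\mathrm{RS}$ if the node is a line.
\end{definition}

There are $O(\Delta^{t-1})$ nodes, so their contents have $O(v)$ bits in total.

We next describe the small part of the code that a test inspects in full. \emph{Samples} are sequences $S_1,\dots,S_t\in[\Delta]^r$ and $T_1,\dots,T_{t-1}\in[J]^r$. We treat them as multisets and always count with multiplicity. They determine the following objects.
\begin{itemize}
\item The \emph{grid} is $G=S_1\times\dots\times S_t$.
\item The \emph{cells} are the symbols $\tau_I(p)$ with $0\le\ell\le t-1$, $I\in T_1\times\dots\times T_\ell$ and $p\in S_{\ell+1}\times\dots\times S_t$, regarded as formal variables. The cells with $\ell=0$ are the points of $G$.
\item The \emph{anchors} are the lines that meet $G$, and the nodes $(I,p)$ with $I\in T_1\times\dots\times T_\ell$ and $p\in S_{\ell+2}\times\dots\times S_t$.
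\end{itemize}
A word $a$ for an anchor has a \emph{view}, which is an assignment to at most $2r$ cells. A line assigns the entries of $a$ to the points of $G$ on it. A node $(I,p)$ of level $\ell$ assigns $a(u)$ to $\tau_I(u,p)$ for each $u\in S_{\ell+1}$. If $\ell\le t-2$, it also assigns $h_i(a)$ to $\tau_{(I,i)}(p)$ for each $i\in T_{\ell+1}$.

Suppose every anchor $\nu$ is given a set $V_\nu$ of views. An assignment to all cells is \emph{consistent} if it extends a member of every $V_\nu$. The restriction of a consistent assignment to $G$ is called a \emph{survivor}.

\begin{theorem}[Threshold property]\label{thm:threshold}
Let every node $\nu$ have a list $L_\nu$ of words, with $\sum_\nu|L_\nu|\le\beta\Delta^{t-1}$. Then there are samples such that:
\begin{description}
\item[(i)] for every line of direction $d$, any two words in its list differ on at least $r/4$ members of $S_d$;
\item[(ii)] the lists of the anchors have total size at most $\Lambda$;
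\item[(iii)] if $V_\nu$ is the set of views of the words in $L_\nu$, there are at most $20\beta$ survivors.
\end{description}
\end{theorem}
\begin{proof}
Order every list of size at most $\Lambda$ as in Lemma~\ref{lem:hash}. Choose the members of the samples uniformly and independently. There are at most $v^3$ listed words in total. Each of the following four events has probability at least $0.9$.
\begin{itemize}
\item Property (i). A given pair of words violates it with probability at most $e^{-r/8}$, and there are at most $v^6$ pairs.
\item Property (ii). With multiplicity there are at most $2tr^{t-1}$ anchors. Each is uniform over the lines of one direction or the nodes of one level, hence over at least $\Delta^{t-1}$ nodes. Its list therefore has expected size at most $\beta$, and Markov's inequality applies.
\item[(A)] The lists of the $r^{t-1}$ anchors of level $t-1$ have total size at most $10\beta r^{t-1}$. The reason is the same.
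\item[(B)] In every ordered list of a node of level $\ell\le t-2$, every word is shadowed by at most $2\eps r$ members of $T_{\ell+1}$. A given word violates this with probability at most $e^{-2\eps^2r}\le v^{-4}$.
\end{itemize}
Fix samples for which all four events hold. By (ii), the list of every anchor is ordered. It remains to prove (iii).

\medskip\noindent\emph{Survivors are far apart.} Let $\alpha\ne\alpha'$ be survivors, and identify $G$ with $[r]^t$. On each line of $G$, both agree with listed words. By (i), they differ there in no point or in at least $r/4$ points. By induction on $t$, a nonempty subset of $[r]^t$ with this property has at least $(r/4)^t$ points. So $\alpha$ and $\alpha'$ differ on at least a $4^{-t}$ fraction of $G$.

\medskip\noindent\emph{Top words decode the grid.} For $I=(i_1,\dots,i_{t-1})\in T_1\times\dots\times T_{t-1}$ and $p\in G$, consider the chain of anchors
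\[
\nu_\ell=\bigl((i_1,\dots,i_\ell),(p_{\ell+2},\dots,p_t)\bigr),\qquad0\le\ell\le t-1.
\]
The top node $\nu_{t-1}$ depends only on $I$. For a word $a$ in its list, define $D_{I,a}:G\to\F$ as follows. Put $a_{t-1}=a$. For $\ell=t-2,\dots,0$, let $a_\ell$ be the first word of $L_{\nu_\ell}$ with
\[
h_{i_{\ell+1}}(a_\ell)=a_{\ell+1}(p_{\ell+2}),
\]
or the zero word if there is none. Put $D_{I,a}(p)=a_0(p_1)$.

Let $\alpha$ be a survivor. Fix a consistent assignment that extends it, and for every anchor $\nu$ a word $a^*_\nu\in L_\nu$ whose view agrees with this assignment. The nodes $\nu_\ell$ and $\nu_{\ell+1}$ share a cell, so
\[
h_{i_{\ell+1}}(a^*_{\nu_\ell})=a^*_{\nu_{\ell+1}}(p_{\ell+2}).
\]
Start the decoder at $a=a^*_{\nu_{t-1}}$. If $i_{\ell+1}$ does not shadow $a^*_{\nu_\ell}$ for any $\ell\le t-2$, then downward induction gives $a_\ell=a^*_{\nu_\ell}$ for all $\ell$. In that case $D_{I,a}(p)=\alpha(p)$.

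Now take $I$ and $p$ at random. The node $\nu_\ell$ does not depend on $i_{\ell+1}$, so by (B) each level is shadowed with probability at most $2\eps$. Hence $D_{I,a}(p)\ne\alpha(p)$ with probability at most $2\eps t$. By Markov's inequality, for at least half of all $I$ there is a listed top word $a$ such that $D_{I,a}$ differs from $\alpha$ on at most a $4\eps t=4^{-t}/4$ fraction of $G$.

\medskip\noindent\emph{Counting.} Survivors are $4^{-t}$ apart, so a pair $(I,a)$ is this close to at most one of them. Each survivor uses at least $r^{t-1}/2$ pairs, and by (A) there are at most $10\beta r^{t-1}$ pairs. This proves (iii).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:reduction}
For every integer $t\ge3$ there is a constant $c$ with the following property. Let $\Gamma$ be a $(K,b,m,w)$-instance and put $v=Kb$. Suppose that $b\ge c$ and $v\le b^{t/2}$, and let $1\le\gamma\le v$ be an integer. Put
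\[
\lambda=\Bigl\lceil c\gamma\bigl(\log m+\min\{w\log^{t+1}v,\ K\log(2\gamma)+\log^{t+1}v\}\bigr)\Bigr\rceil.
\]
One can compute an integer $k$ with $K\le k\le cK$, and an instance $\Gamma'$ with $k2^b$ sets and at most $2^\lambda$ elements, such that:
\begin{itemize}
\item (Completeness) If $\Gamma$ is solvable, then $\OPT(\Gamma')\le k$.
\item (Soundness) If $\Gamma$ is not solvable, then $\OPT(\Gamma')>\gamma k$.
\item The reduction is deterministic and runs in time $2^{O(b+\lambda+\gamma v^{1/t}\log^tv)}$.
\end{itemize}
\end{theorem}

\begin{proof}
We use the parameters of Section~\ref{sec:code}. Since $v\le b^{t/2}$, we have $\Delta=O(\sqrt b)$ and $s=O(\log b)$. Thus $\Delta s\le b$ for large $b$.

\medskip\noindent\textbf{The sets.} Let $E:\{0,1\}^b\to\{0,1\}^{6b}$ be a code of relative distance at least $1/4$. The greedy construction finds one in time $2^{O(b)}$, because a ball of relative radius $1/4$ has at most $2^{5b}$ points. The \emph{message} of a selection $x$ is the $6b\times K$ bit matrix whose $j$-th column is $E(x_j)$, written row after row. We encode it by the hashed tensor code. One row is stored on at most $2K/(\Delta s)+2$ lines of direction $t$.

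The instance $\Gamma'$ has $K$ \emph{main} groups, whose labels are the sets $x_j$ of $\Gamma$. The nodes are packed into \emph{auxiliary} groups, with at most $g=\lfloor b/(\Delta s)\rfloor$ nodes in each. A label of an auxiliary group gives a word to each of its nodes. The total number of groups is
\[
k=K+\bigl\lceil O(\Delta^{t-1})/g\bigr\rceil=O(K).
\]
This number does not depend on $\beta$, and we take $\beta=\gamma\lceil k/K\rceil=O(\gamma)$.

\medskip\noindent\textbf{The tests.} A test consists of samples, a sequence of rows $\rho\in[6b]^r$, a set $V_\nu$ of views for every anchor, and one \emph{branch} for every survivor. The branch of a survivor $\alpha$ has three parts.
\begin{itemize}
\item An element $e$ of $\Gamma$.
\item For each $j$ in the scope of $e$, a bit string $z_j$ of length at most $r$. It claims that the message has the bit $z_j(n)$ in position $(\rho_n,j)$, for each $n\le|z_j|$. Let $P\subseteq[\Delta]^{t-1}$ be the set of all $p$ such that the line $(p,*)$ stores a claimed position.
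\item A \emph{table} of values $f_d(p_1,\dots,p_d,u)\in\F$. Here $1\le d\le t-1$, the tuple $(p_1,\dots,p_d)$ is a prefix of a member of $P$, and $u\in S_{d+1}\times\dots\times S_t$. We also write $f_0=\alpha$.
\end{itemize}
The test imposes (C1) once, and (C2)--(C4) for every branch.
\begin{description}
\item[(C1)] The word of each anchor $\nu$ has its view in $V_\nu$.
\item[(C2)] For each table entry $f_d(p_1,\dots,p_d,u)$, the word $a$ of the line $(p_1,\dots,p_{d-1},*,u)$ obeys the following rule. If $a(u')=f_{d-1}(p_1,\dots,p_{d-1},u',u)$ for all $u'\in S_d$, then $a(p_d)=f_d(p_1,\dots,p_d,u)$.
\item[(C3)] For each $p\in P$, the word $a$ of the line $(p,*)$ obeys the following rule. If $a(u')=f_{t-1}(p,u')$ for all $u'\in S_t$, then $a$ agrees with all claims about positions stored on this line.
\item[(C4)] For each $j$ in the scope of $e$, the label $x_j$ obeys the following rule. If the bits of $E(x_j)$ at $\rho_1,\dots,\rho_{|z_j|}$ spell $z_j$, then the set $x_j$ does not contain $e$.
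\end{description}
A label is allowed if it meets every condition imposed on it or on one of its words.

We write a test by listing the samples, $\rho$, the sets $V_\nu$, and then the branches in lexicographic order of their survivors. The survivors, the sets $P$ and the domains of the tables need not be written, since the preceding data determine them. The universe of $\Gamma'$ consists of all tests written with fewer than $\lambda$ bits.

There are at most $tr^t$ cells, so the survivors can be found by brute force in time $2^{O(\log^{t+1}v)}$. Hence the tests and their incidences can be listed in time $2^{O(b+\lambda)}$. Constructing the hash functions takes time $q^{O(\Delta\Lambda)}=2^{O(\gamma v^{1/t}\log^tv)}$.

\medskip\noindent\textbf{Completeness.} Let $x$ cover the universe of $\Gamma$. Choose the labels $x_j$, and give every node its content. Suppose that some test allows all $k$ of these labels.

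By (C1), the true values of the cells are consistent. So $\alpha=\tau|_G$ is a survivor, and we consider its branch. By (C2) and induction on $d$, every entry of its table equals the value of $\tau$ at that point. By (C3), all claims of the strings $z_j$ are true. By (C4), no set $x_j$ contains $e$. This is a contradiction, so the $k$ chosen sets form a cover.

\medskip\noindent\textbf{Soundness.} Suppose that $\Gamma$ is not solvable, and take any family of at most $\gamma k$ sets of $\Gamma'$. Let $L_j$ be the list of its labels in main group $j$. Let $L_\nu$ be the list of words that its labels give to node $\nu$. Since $\Delta^ts\ge v=Kb$,
\[
\sum_\nu|L_\nu|\le g\gamma k\le\frac{b\gamma k}{\Delta s}\le\frac{\gamma k}{K}\Delta^{t-1}\le\beta\Delta^{t-1}.
\]
We build a short test that allows all these labels. Take the samples and the sets $V_\nu$ from Theorem~\ref{thm:threshold}. Then all listed words meet (C1).

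To choose $\rho$, draw an infinite sequence of independent uniform rows. Let $r_j$ be the least $n\ge0$ such that the labels in $L_j$ have pairwise distinct code bits on $\rho_1,\dots,\rho_n$. Then $\Pr[r_j>n]\le|L_j|^2(3/4)^n$. It follows that $\mathbb E\,r_j=O(\log(|L_j|+2))$, and that all $r_j$ are at most $r$ with probability $1-o(1)$. We have $\sum_j|L_j|=O(\gamma K)$. By concavity and Markov's inequality, we can therefore fix $\rho$ so that
\begin{equation}\label{eq:rows}
r_j\le r\quad\text{for all }j,\qquad\sum_{j\in[K]}r_j=O(K\log(2\gamma)).
\end{equation}

Fix a survivor $\alpha$. We define arrays $F_d$ on $[\Delta]^d\times S_{d+1}\times\dots\times S_t$, starting from $F_0=\alpha$. On each line of direction $d$ in this domain, let $F_d$ be the listed word that agrees with $F_{d-1}$ at the positions $S_d$, or zero if there is none. By property (i), at most one listed word qualifies.

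Read a message matrix from the positions of $F_t$ where the message is stored. For each $j\in[K]$, let $z_j$ consist of its bits in positions $(\rho_1,j),\dots,(\rho_{r_j},j)$. At most one label of $L_j$ has code bits that spell $z_j$. Call this label $x^\alpha_j$, and choose $x^\alpha_j$ arbitrarily if there is none.

Since $\Gamma$ is not solvable, $x^\alpha$ misses some element $e$. The branch of $\alpha$ consists of $e$, the strings $z_j$ for $j$ in its scope, and the required entries of $F_1,\dots,F_{t-1}$. A listed word that meets the premise of (C2) or (C3) is the word used to define the corresponding array, so it meets the conclusion. A listed label that meets the premise of (C4) is $x^\alpha_j$, which misses $e$. Thus the test allows every chosen label.

It remains to bound the length of this test. By (ii), the samples, $\rho$ and the views take $O(\Lambda rs)=O(\gamma\log^{t+1}v)$ bits. By (iii), there are $O(\gamma)$ branches. Each branch takes
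\[
O\Bigl(\log m+w+\sum_{j\in\mathrm{scope}(e)}r_j+|P|\,r^{t-1}s\Bigr)
\]
bits, which we estimate in two ways.
\begin{itemize}
\item The sum and $|P|$ are both at most $wr$. This gives $O(\log m+w\log^{t+1}v)$.
\item All claimed positions lie in $r$ rows, so $|P|\le r(2K/(\Delta s)+2)$. Using $r^t\le\Delta$, $w\le K$ and \eqref{eq:rows}, this gives $O(\log m+K\log(2\gamma)+\log^{t+1}v)$.
\end{itemize}
For large enough $c$ the test has fewer than $\lambda$ bits. It is then an element of $\Gamma'$ that the family does not cover.
\end{proof}

We now derive the first three results of the introduction. We may assume that $\gamma$ is an integer.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $K=k$ copies of the input family as the groups, and put $w=K$. Let $c$ be the constant of Theorem~\ref{thm:reduction} for $t=4$, and let $b=\max\{\lceil\log N\rceil,K,\gamma,\lceil c\rceil\}$. Repeat sets so that each group has $2^b$ of them. The resulting instance is solvable if and only if $\OPT\le k$, and $v\le b^2$.

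For constant $\gamma$, the second term of the minimum gives $\lambda=O(\log m+b)$. Also $\gamma v^{1/4}\log^4v=O(b)$. The running time is therefore $(m2^b)^{O(1)}=2^{O(k)}|\Gamma|^{O(1)}$, and the new parameter is at most $ck$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logsnp}]
Deciding whether an $n$-vertex graph has a dominating set of size at most $\log n$ is $\LOGSNP$-complete \cite{PY96}. This is \ksc{} on the closed neighborhoods. Theorem~\ref{thm:linear} turns it, in polynomial time, into a $2\gamma$-gap instance with $k=O(\log n)$. Adding $2^k$ empty sets proves the first claim.

For tournaments we use a gadget of the kind known from the exact problem \cite{PY96,DF95}. Put $h=2\gamma k$. Graham and Spencer \cite{GS71} proved that in the Paley tournament $H$ of prime order greater than $h^22^{2h-2}$, every set of at most $h$ vertices is beaten by a common vertex. Here such an $H$ has polynomial size.

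Our tournament has a vertex for every set, a vertex $(e,p)$ for every element $e$ and $p\in H$, and one more vertex $z$. Its arcs are as follows.
\begin{itemize}
\item The vertex $z$ beats all sets and loses to all pairs.
\item A set beats $(e,p)$ exactly when it contains $e$.
\item The pair $(e,p)$ beats $(e',p')$ whenever $p$ beats $p'$ in $H$.
\end{itemize}
The remaining arcs are arbitrary. A cover together with $z$ is a dominating set, so in the yes case $k+1$ vertices suffice.

In the no case, let $D$ have at most $h$ vertices. Some element $e$ is missed by the sets in $D$, and some $p\in H$ beats the second coordinate of every pair in $D$. Then $(e,p)$ is neither in $D$ nor beaten by a member of $D$. So the domination number exceeds $h\ge\gamma(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nearlog}]
Take a CNF formula with $v_0$ variables, polynomially many clauses, and width at most $\lceil\log^2v_0\rceil$. Let $b=\lceil v_0^{1/(1+\theta)}\rceil$ and $K=\lceil v_0/b\rceil$, and add dummy variables to reach $v=Kb=\Theta(v_0)$. Fix an integer $t$ with $t>2(1+\theta)$ and $1/t<\theta/(1+\theta)$.

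Apply Theorem~\ref{thm:reduction} with $\gamma=\lfloor b/\log^{t+4}b\rfloor$. For large $v_0$, the first term of the minimum gives $\lambda=O(\gamma\log^{t+3}b)\le b$. As $\log N=b+O(\log b)$, the output satisfies
\[
|U|\le N,\qquad k=\Theta(\log^\theta N),\qquad k\log N=\Theta(v_0),\qquad\gamma\ge\frac{\log N}{(\log\log N)^{t+5}}.
\]
The reduction takes time $2^{O(bv^{1/t})}=2^{v_0^{1-\Omega(1)}}$.

An $N^{o(k)}$ time algorithm would decide the formula in time $2^{o(v_0)}$. Together with Lemma~\ref{lem:width}, this contradicts CNF-ETH. For 3SAT no width reduction is needed. An $N^{k^{1-\eps}}$ time algorithm would then give total time $2^{v_0^{1-\Omega(1)}}$, contradicting Weak ETH.
\end{proof}

\section{A Reduction of Rate Close to One}\label{sec:rate}

We need two known facts about codes, which are derived in the Appendix.

\begin{lemma}\label{lem:ldc}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $v$. One can construct in polynomial time a linear map $D:\F_2^v\to\F_2^{v'}$, with $v'\le(1+\eps)v$, such that for every set of at most $\delta v'$ erased coordinates, each bit of $x$ is determined by at most $v^\eps$ unerased coordinates of $D(x)$. The choice of these coordinates does not depend on $x$.
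\end{lemma}

\begin{lemma}\label{lem:base}
For all $0<\eta<1$ and $L$, and every sufficiently large integer $\sigma$, there is $L'$ such that the following holds for all large $n$. One can find in time $2^{O(n^2)}$ a linear code over $\F_{2^\sigma}$ of length $n$, dimension at least $n-\lceil\eta n\rceil$ and distance at least $\eta n/2$. Moreover, given lists of at most $L$ symbols on at least $(1-\eta/4)n$ positions, at most $L'$ codewords lie in all the lists.
\end{lemma}

\begin{theorem}\label{thm:rate}
For every $0<\eps<1$ and $\gamma\ge1$ there are constants $\sigma\ge2/\eps$ and $c$ with the following property. Let $\varphi$ be a CNF formula with $v\ge c$ variables, $m$ clauses and width at most $w$, where $w\ge1$. Let $b\le v/2$ be a positive multiple of $\sigma$. One can compute an integer $k$ with $v/b\le k\le(1+\eps)v/b+1$, and an instance $\Gamma'$ with $k2^b$ sets and at most $2^{wv^\eps}m^c$ elements, such that:
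\begin{itemize}
\item (Completeness) If $\varphi$ is satisfiable, then $\OPT(\Gamma')\le k$.
\item (Soundness) If $\varphi$ is unsatisfiable, then $\OPT(\Gamma')>\gamma k$.
\item The reduction is deterministic and runs in time $2^{O(b+wv^\eps)}m^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose the following constants, in this order:
\begin{itemize}
\item $t=\lceil3/\eps\rceil$ and $\eta=\eps/(8t)$;
\item $\delta$ from Lemma~\ref{lem:ldc} applied with $\eps/3$;
\item $\xi=(\delta/4)(\eta/4)^t$ and $L=\lceil8\gamma/(\eta\xi)\rceil$;
\item $\sigma\ge2/\eps$ and $L'$ from Lemma~\ref{lem:base};
\item an integer $r$ with $L'^2e^{-\eta^2r/8}\le\xi$.
\end{itemize}

\medskip\noindent\textbf{The sets.} Let $n$ be least with $(n-\lceil\eta n\rceil)^t\sigma\ge v'$. Write $D(x)$ into the free positions of the $t$-th tensor power of the code of Lemma~\ref{lem:base}, padding with zeros. Call the resulting codeword $\tau_x$. The map $x\mapsto\tau_x$ is $\F_2$-linear. We have $n=O(v^{\eps/3})$ and, for large $v$,
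\[
v\le v'\le n^t\sigma\le(1+\eps)v\le2v'.
\]
Pack the $n^t$ positions into $k=\lceil n^t\sigma/b\rceil\ge2$ groups of at most $b/\sigma$ positions. A label gives a symbol to each position of its group.

\medskip\noindent\textbf{The tests.} Let $c_1$ be a large constant. A test consists of a set $W$ of at most $c_1wv^{2\eps/3}$ positions, a list of at most $L$ symbols for each of them, and at most $c_1$ clauses. It allows the labels whose symbols on $W$ lie in the lists. We keep the test only if it is \emph{valid}: no $x$ that satisfies its clauses has $\tau_x$ in the lists throughout $W$.

Validity depends only on $\tau_x|_W$ and the variables of these clauses. Their joint values form an $\F_2$-subspace of dimension $O(|W|+w)$, which we can enumerate. The bounds on size and time follow.

\medskip\noindent\textbf{Completeness.} If $x$ satisfies $\varphi$, then no valid test allows all $k$ labels of $\tau_x$.

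\medskip\noindent\textbf{Soundness.} Suppose that $\varphi$ is unsatisfiable, and take a family of at most $\gamma k$ sets. A position is \emph{heavy} if the family has more than $L$ sets in its group, and \emph{light} otherwise. Each light position gets the list of symbols that the chosen labels give it. At most a $2\gamma/L\le\eta\xi/4$ fraction of the positions is heavy. The \emph{candidates} of a line are the codewords that lie in the lists at all of its light positions.

Choose $S_1,\dots,S_t\in[n]^r$ uniformly and independently. Let $G_d=[n]^d\times S_{d+1}\times\dots\times S_t$, again counted with multiplicity. The \emph{sampled points} of a line of direction $d$ in $G_d$ are its $r$ points at the positions $S_d$. They lie in $G_{d-1}$. Inductively, such a line is \emph{solved} if:
\begin{description}
\item[(a)] it has at most $\eta n/4$ heavy positions;
\item[(b)] any two of its candidates differ on more than $\eta r/4$ sampled points;
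\item[(c)] when $d\ge2$, at most $\eta r/4$ sampled points lie on unsolved lines of direction $d-1$.
\end{description}
Let $\pi_d$ be the probability, over the samples and a random line of direction $d$ in $G_d$, that the line is unsolved. Put $\pi_0=0$.

The random line is uniform among all lines of direction $d$ and is independent of $S_d$. By Markov's inequality, (a) fails with probability at most $\xi$. If (a) holds, there are at most $L'$ candidates, so (b) fails with probability at most $L'^2e^{-\eta^2r/8}\le\xi$. A random sampled point lies on a random line of direction $d-1$ in $G_{d-1}$, so (c) fails with probability at most $(4/\eta)\pi_{d-1}$. Hence
\[
\pi_d\le2\xi+(4/\eta)\pi_{d-1},\qquad\text{and so}\qquad\pi_t\le2\xi(4/\eta)^t=\delta/2.
\]
Fix samples for which at most a $\delta/2$ fraction of the lines of direction $t$ is unsolved. These lines store at most $\delta v'$ coordinates of $D(x)$, which we regard as erased. For each variable, fix at most $v^{\eps/3}$ unerased coordinates that determine it.

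Consider any labeling $\alpha:G_0\to\F_{2^\sigma}$. There are at most $2^{\sigma r^t}=O(1)$ of them. We decode the solved lines in order of direction. A line of direction $1$ receives the candidate that agrees with $\alpha$ on its sampled points. A line of direction $d\ge2$ receives the candidate that agrees with the decoded values at those sampled points that lie on solved lines of direction $d-1$. By (b) and (c), at most one candidate qualifies. If none does, the line receives zero.

The decoding of one line involves a set of at most $1+r+\dots+r^{t-1}$ lines, including itself, and this set does not depend on $\alpha$. Induction on the direction gives the following fact.
\begin{itemize}
\item[$(\star)$] If $\tau_x$ agrees with $\alpha$ on $G_0$, and lies in the lists at the light positions of all the lines involved, then $\tau_x$ equals the decoded word on that line.
\end{itemize}

Define an assignment $x^\alpha$ by computing each variable from the decoded values of its fixed coordinates, arbitrarily if these values fit no codeword. Choose a clause $C_\alpha$ that $x^\alpha$ violates. Let $W$ consist of the light positions on all lines involved in computing the variables of all the clauses $C_\alpha$. Then $|W|=O(wv^{\eps/3}n)\le c_1wv^{2\eps/3}$.

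The test formed by $W$, its lists and the clauses $C_\alpha$ allows every chosen label. It is also valid. Indeed, suppose that $\tau_x$ lies in the lists on $W$, and put $\alpha=\tau_x|_{G_0}$. By $(\star)$, $x$ agrees with $x^\alpha$ on the variables of $C_\alpha$, so $x$ violates $C_\alpha$. Thus the family is not a cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Suppose that such an algorithm exists, with $\eps<1$. Fix $0<\eps'\le\eps/6$ with $\eps'<1/(1+\theta)$. Given a formula with $v$ variables and $v^C$ clauses, apply Lemma~\ref{lem:width}, and then Theorem~\ref{thm:rate} with $\eps'$. Choose the multiple $b$ of $\sigma$ according to the range.
\begin{itemize}
\item For $k=\Theta(\log^\theta N)$, take $b=\Theta(v^{1/(1+\theta)})$.
\item For $k=\Theta(N^\theta)$, take $b=\frac{1-\theta}{\theta}\log\frac v{\log v}+O(1)$. For $\theta=1$ this is $b=\sigma$.
\end{itemize}
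We have $\log|U|=O(v^{\eps'}\log^2v)$. For large $v$, this is at most $\log N$ in the first range and at most $N^\eps$ in the second. In both ranges $b=o(v)$ and $b\ge2/\eps'$, so
\[
\binom Nk\le(e2^b)^k\le2^{(1+\eps')bk}\le2^{(1+\eps')^2v+o(v)}.
\]
All other factors in the running time are $2^{o(v)}$. The formula is therefore decided in time $2^{(1-\eps)(1+\eps')^2v+o(v)}=O(2^{(1-\eps/2)v})$. This holds for every $C$, which contradicts CNF-SETH.
\end{proof}

\section{Conclusion}

A gap for \ksc{} can be created with linear witness length, well beyond the range of fixed parameters. For constant ratios and CNF inputs, the leading constant can be taken close to $1$. Three questions remain.

\begin{question}
For polylogarithmic $k$, does ratio $(\log N)^{1-\eps}$ require time $N^{(1-o(1))k}$ under CNF-SETH?
\end{question}

The refutations of Section~\ref{sec:main} are short because every symbol is stored on several lines, and this redundancy is what keeps the rate away from $1$.

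\begin{question}
Can the factor $(\log\log N)^c$ be removed from Theorem~\ref{thm:nearlog}?
\end{question}

Each of our branches names a clause, which already costs about $\log\log N$ bits. The last question is from \cite{LRSW23}.

\begin{question}
Is some super-constant ratio $\mathsf{W[2]}$-hard?
\end{question}

Our new universe has size $|U|^{\Omega(\gamma)}$. By \cite{LZ26}, a positive answer would make exact \ksc{} $\mathsf{W[2]}$-hard, under randomized Turing reductions, on universes of size $N^{o(1)}$.

\begin{thebibliography}{LRSW23}\small
\bibitem[BDF+26]{BDF26} MIT Hardness Group, J.~Brunner, E.~D.~Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.
\bibitem[CCK+17]{CCK17} P.~Chalermsook, M.~Cygan, G.~Kortsarz, B.~Laekhanukit, P.~Manurangsi, D.~Nanongkai, L.~Trevisan. From Gap-ETH to FPT-inapproximability: Clique, dominating set, and more. FOCS 2017.
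\bibitem[CL19]{CL19} Y.~Chen, B.~Lin. The constant inapproximability of the parameterized dominating set problem. SIAM J. Comput., 2019.
\bibitem[DF95]{DF95} R.~Downey, M.~Fellows. Parameterized computational feasibility. In Feasible Mathematics II, 1995.
\bibitem[DS14]{DS14} I.~Dinur, D.~Steurer. Analytical approach to parallel repetition. STOC 2014.
\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. J. ACM, 1998.
\bibitem[GGR11]{GGR11} P.~Gopalan, V.~Guruswami, P.~Raghavendra. List decoding tensor products and interleaved codes. SIAM J. Comput., 2011.
\bibitem[GKS13]{GKS13} A.~Guo, S.~Kopparty, M.~Sudan. New affine-invariant codes from lifting. ITCS 2013.
\bibitem[GR26]{GR26} V.~Guruswami, X.~Ren. Almost optimal FPT inapproximability for $k$-SetCover. arXiv:2609.19685, 2026.
\bibitem[GS71]{GS71} R.~Graham, J.~Spencer. A constructive solution to a tournament problem. Canad. Math. Bull., 1971.
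\bibitem[HRW20]{HRW20} B.~Hemenway, N.~Ron-Zewi, M.~Wootters. Local list recovery of high-rate tensor codes and applications. SIAM J. Comput., 2020.
\bibitem[KLM19]{KLM19} Karthik C.~S., B.~Laekhanukit, P.~Manurangsi. On the parameterized complexity of approximating dominating set. J. ACM, 2019.
\bibitem[KN21]{KN21} Karthik C.~S., I.~Livni-Navon. On hardness of approximation of parameterized set cover and label cover: Threshold graphs from error correcting codes. SOSA 2021.
\bibitem[KPS+26]{KPS26} M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue, M.~Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.
\bibitem[KST23]{KST23} C.~Koch, C.~Strassle, L.-Y.~Tan. Superpolynomial lower bounds for decision tree learning and testing. SODA 2023.
\bibitem[Lin19]{Lin19} B.~Lin. A simple gap-producing reduction for the parameterized set cover problem. ICALP 2019.
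\bibitem[LRSW23]{LRSW23} B.~Lin, X.~Ren, Y.~Sun, X.~Wang. Constant approximating parameterized $k$-SetCover is W[2]-hard. SODA 2023.
\bibitem[LZ26]{LZ26} B.~Lin, X.~Zheng. Near-logarithmic inapproximability of parameterized set cover. arXiv:2609.19623, 2026.
\bibitem[MV88]{MV88} N.~Megiddo, U.~Vishkin. On finding a minimum dominating set in a tournament. Theoret. Comput. Sci., 1988.
\bibitem[PY96]{PY96} C.~Papadimitriou, M.~Yannakakis. On limited nondeterminism and the complexity of the V-C dimension. J. Comput. Syst. Sci., 1996.
\bibitem[Sch05]{Sch05} R.~Schuler. An algorithm for the satisfiability problem of formulas in conjunctive normal form. J. Algorithms, 2005.
\bibitem[ZP81]{ZP81} V.~Zyablov, M.~Pinsker. List concatenated decoding. Problemy Peredachi Informatsii, 1981.
\end{thebibliography}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:ldc}]
Let $\mu=\lceil2/\eps\rceil$, and let $\eta>0$ be small. We use the following theorem of Guo, Kopparty and Sudan \cite{GKS13} on lifted Reed--Solomon codes. There is $\delta_0>0$ such that, for every large power of two $q$, the functions $\F_q^\mu\to\F_q$ that have degree at most $(1-\delta_0)q$ on every affine line form a space of dimension at least $(1-\eta)q^\mu$. A systematic encoder for this space can be found by linear algebra in time $q^{O(1)}$.

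Suppose that at most a $\delta_0/3$ fraction of the points is erased. By averaging, every point lies on an affine line with at most $\delta_0q/2$ erased points. The unerased points of this line determine the value at the given point.

Encode each symbol by a binary linear code of rate at least $1-\eta$ and constant relative distance $\delta_1$, found greedily. A symbol is determined by its unerased bits unless at least a $\delta_1$ fraction of them is erased. So the binary code tolerates a $\delta_0\delta_1/3$ fraction of erasures, and each message bit is determined by $O(q\log q)$ unerased bits.

The message length $\lceil(1-\eta)q^\mu\rceil\log q$ grows by a bounded factor when $q$ doubles. Take the largest such length that is at most $\eta v$. Cut $x$ into a bounded number of pieces of this length, pad the last one, and encode the pieces separately. The total length is at most $(1+\eta)v/(1-\eta)^2\le(1+\eps)v$. The tolerated fraction of erasures is still a positive constant, and $q\le v^{\eps/2}$.
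\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
This is the argument of Zyablov and Pinsker \cite{ZP81}. Let $Q=2^\sigma\ge(4L)^{4/\eta}$, and take a uniformly random parity-check matrix with $\lceil\eta n\rceil$ rows. Any $d$ linearly independent vectors all lie in the code with probability at most $Q^{-\eta nd}$.

At most $2^nQ^{\eta n/2}$ vectors have weight less than $\eta n/2$. So the distance bound fails with probability at most $2^nQ^{-\eta n/2}=o(1)$.

There are at most $2^n(Q+1)^{Ln}\le Q^{(2L+1)n}$ choices of positions and lists. Each choice admits at most $L^nQ^{\eta n/4}\le Q^{\eta n/2}$ vectors. Put $d=\lceil(4L+4)/\eta\rceil$. The probability that some choice admits $d$ linearly independent codewords is at most
\[
Q^{(2L+1)n}\cdot Q^{\eta nd/2}\cdot Q^{-\eta nd}\le Q^{-n}.
\]
Hence a code with both properties exists, with $L'=Q^d$. There are $2^{O(n^2)}$ matrices, and each can be checked in time $2^{O(n)}$.
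\end{proof}

\end{document}
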